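\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\setlist{topsep=0em,partopsep=0em,parsep=0em,itemsep=0em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand\AA{\mathbb A}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\cO{\mathcal O}
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\norm[1]{\lVert#1\rVert}
\newcommand\rd{\operatorname{rd}}
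\newcommand\Proj{\operatorname{Proj}}
\newcommand\Pic{\operatorname{Pic}}

\begin{document}

\title{Bend-and-break over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a bend-and-break theorem in which curves are replaced by algebraic points and intersection numbers by heights.
Let $X$ be a smooth projective $n$-fold over a number field, and let $D$ be a simple normal crossings divisor, possibly empty.
Every point $P\notin D$ with $h_{K_X+D}(P)\leq-C\sqrt{1+h(P)}$ lies on a rational curve, meeting $D$ only at infinity, whose coefficients are no larger than the coordinates of $P$ at any place.
The other end of this curve has height at most $h(P)+h_{K_X+D}(P)/(n+1)$, up to a square root error, and the constant $n+1$ is optimal.
On a Fano variety, every rational point of large multiplicative height $H$ lies on a rational curve, over an extension of bounded degree, which carries $H^\theta$ points of height at most $2H$.
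The main ingredient is a Siegel lemma for jets.
It suffers a loss at the archimedean places, but remains strong enough to carry out the jet construction of Dong, Gao, Guo, Sun, Wu, and Xie over number fields.
\end{abstract}

\section{Introduction}

Negativity of the canonical bundle produces rational curves.
The basic result is the bend-and-break theorem of Mori \cite{mori} and Miyaoka--Mori \cite{miyaokamori}: if a curve in a smooth projective variety $X$ has negative canonical degree, then there is a rational curve through each of its points.
These rational curves appear when the given curve is deformed until it falls apart.
They are therefore small in comparison with it, in a sense which is now known with the optimal constant $\dim X+1$ \cite{jlr}.

In the dictionary between function fields and number fields, a curve in $X$ corresponds to a point $P\in X(\Qbar)$, and its degree corresponds to the height of $P$.
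One therefore expects a point of very negative canonical height to lie on a rational curve which is \emph{arithmetically} small in comparison with it.
Mori's argument says nothing about this problem, since $P$ cannot be deformed and $\operatorname{Spec}\ZZ$ has no Frobenius.
We prove that the expectation is correct, in all dimensions and for logarithmic pairs (Theorems \ref{main} and \ref{mainbounded}).
We know of no earlier theorem of this kind, nor of a precise conjecture in print.

The closest earlier work is that of Dong--Gao--Guo--Sun--Wu--Xie \cite{jets}, who recently constructed Mori's rational curves in characteristic zero using jets (an analytic construction on Fano manifolds is due to Du--Guo--Xie \cite{duguoxie}).
Their method finds a curve of negative degree in a weighted projective bundle of jets along the given curve, and turns it into a ruled surface.
Chen--Tseng \cite{chentseng} used it to prove the logarithmic bend-and-break conjecture of Keel--McKernan \cite{keelmckernan}.
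We follow the same outline.
\emph{Our main task is to find jets which are small at all places at once}, with estimates uniform in the point and in the order of the jet (see Section \ref{introsiegel}).
The arithmetic algebraicity theorems of Bost \cite{bost} are related in spirit, as is their geometric counterpart due to Bogomolov--McQuillan \cite{bogomolovmcquillan}.
They start with a formal germ which is positive in every tangent direction, whereas we are given only the positivity of a determinant.

Our results have two limitations.
First, the canonical height must be negative by a margin of order $\sqrt{h(P)}$, while in geometry any negativity is enough.
Second, the curves are defined over an extension of the field of definition of $P$, so we obtain no new points over the ground field.

\subsection{Small curves through a point}

Fix a smooth, geometrically connected projective variety $X\subseteq\PP^N$ of dimension $n\geq 1$ over a number field $k$.
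Fix a simple normal crossings divisor $D\subseteq X$, possibly empty.
We write $h$ for the absolute logarithmic height on $\PP^N$, and we fix a Weil height
\begin{equation}
\kappa=h_{K_X+D}:X(\Qbar)\to\mathbb R.
\end{equation}
For a vector $p$ and a place $v$, we write $\abs p_v$ for the largest absolute value of an entry of $p$.

\begin{definition}[Small curve]\label{smalldef}
Let $P=[p]\in(X\setminus D)(\Qbar)$.
A \emph{small curve} through $P$ of \emph{radius} $R\geq 1$ and \emph{size} $\sigma\leq 1$ is a polynomial
\begin{equation}
x(z)=p+x_1z+\cdots+x_dz^d,\qquad x_j\in\Qbar^{N+1},\quad d\geq 1,\quad x_d\ne 0,
\end{equation}
with the following properties:
\begin{itemize}
\item For every $z\in\Qbar$, the vector $x(z)$ is nonzero and represents a point of $X\setminus D$.
\item At every finite place, $\abs{x_j}_v\leq\abs p_v$ for all $j$.
\item At every infinite place, $\sum_{j\geq 1}\abs{x_j}_vR^j\leq\sigma\abs p_v$.
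\end{itemize}
\end{definition}

A small curve defines a map $f:\PP^1\to X$ of degree $d$ with $f(0)=P$ and $f^{-1}(D)\subseteq\{\infty\}$.
The whole array of its coefficients has the same height as $P$.
It lets us `bend' $P$ without raising its height: if $\alpha$ is an algebraic integer whose conjugates have absolute value at most $R$ (a root of unity, for example), then
\begin{equation}\label{bend}
h(f(\alpha))\leq h(P)+\log 2.
\end{equation}
At $z=\infty$ the point `breaks', leaving behind the smaller point $f(\infty)=[x_d]$:
\begin{equation}\label{break}
h(f(\infty))\leq h(P)+\log\sigma-d\log R.
\end{equation}

\begin{theorem}\label{main}
There is a constant $C$ with the following property.
Let $P\in(X\setminus D)(\Qbar)$ and $t\geq 0$ satisfy
\begin{equation}\label{hypothesis}
A:=\frac{-\kappa(P)}{n+1}-t\geq C\sqrt{1+h(P)}.
\end{equation}
Then there is a small curve through $P$ of radius $1$, size $e^{-t}$, and degree at most $\lceil\exp(C(1+h(P))/A)\rceil$.
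In particular, if $\kappa(P)\leq-(n+1)C\sqrt{1+h(P)}$, then there is a small curve through $P$ with
\begin{equation}\label{drop}
h(f(\infty))\leq h(P)+\frac{\kappa(P)}{n+1}+C\sqrt{1+h(P)}.
\end{equation}
\end{theorem}

The constant $C$ does not depend on the field of definition of $P$.
The denominator $n+1$ in \eqref{drop} cannot be lowered: for $X=\PP^n$ and $D=\varnothing$ we have $\kappa=-(n+1)h+O(1)$, and heights are non-negative.
One can also arrange that the heights attached to finitely many given base point free line bundles increase by at most a constant from $P$ to $f(\infty)$ (Proposition \ref{otherbundles}).
This corresponds to the fact that the part which breaks off a curve is effective.

When the canonical height is negative by a linear margin, we can bound the field extension as well.

\begin{theorem}\label{mainbounded}
For every $\gamma>0$ and $\Delta\geq 1$, there are $\theta>0$, $\Delta'$, and $h_0$ with the following property.
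Let $P\in(X\setminus D)(\Qbar)$ satisfy $[k(P):k]\leq\Delta$, $h(P)\geq h_0$, and $\kappa(P)\leq-\gamma h(P)$.
Then there is a small curve through $P$ of radius $e^{\theta h(P)}$, size $1$, and degree at most $\Delta'$, whose coefficients lie in an extension of $k$ of degree at most $\Delta'$.
\end{theorem}

\begin{remark}
The content of these theorems lies in the estimates.
On a Fano variety, for example, there is a rational curve through every point by Mori's theorem, and elimination theory gives one through $P$ whose height is at most some large multiple of $1+h(P)$.
Here the multiple is one, and the inequality holds at each place separately.
\end{remark}

\subsection{A Siegel lemma for jets}\label{introsiegel}

We now explain the proof of Theorem \ref{main} and the origin of the square root.

Consider the $J$-jets of arcs through $p$ in the affine cone over $X$.
They form an affine space of dimension $(n+1)J$, in which the $j$th Taylor coefficient has weight $j$ under rescaling of the parameter.
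At each place, we ask that the jet be small in local coordinates suited to that place.
These conditions are not linear, since the coordinates vary with the place.
But the coordinate changes are triangular, and on each Taylor coefficient they have the same Jacobian.
Summing the logarithms of these Jacobians over all places gives $\kappa(P)$, up to a bounded error.

We show (Proposition \ref{siegel}) that such a triangular system of inequalities has a nonzero algebraic solution as soon as a \emph{weighted} logarithmic volume is positive.
A coordinate of weight $j$ counts with the factor $1/j$.
The case $J=1$ is a form of the absolute Siegel lemma of Roy--Thunder \cite{roythunder}, which David--Philippon \cite{davidphilippon} deduced from an inequality of Zhang \cite{zhang}; we use the same inequality.
The harmonic sum which results is familiar from the theory of jet differentials \cite{greengriffiths,demailly}.
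It gives us a gain of order $A\log J$.

We now truncate the jet to a polynomial $x(z)$ of degree $J$.
If $F$ is an equation of $X$, then $F(x(z))$ vanishes to order $J+1$.
The product formula forces its remaining coefficients to vanish once the gain exceeds a fixed multiple of $1+h(P)$ (Proposition \ref{closing}).
Since this multiple is independent of $J$, over a function field we would finish by taking $J$ large.

An archimedean place behaves differently.
A power series with bounded coefficients need not be bounded on the unit disk, so we require the $j$th coefficient to decay like $j^{-2}$.
This costs about $\sum_{j\leq J}2(\log j)/j\approx(\log J)^2$, which eventually overtakes the gain.
We must therefore solve
\begin{equation}
A\log J-(\log J)^2>\mathrm{const}\cdot(1+h(P)),
\end{equation}
and this is possible when $A$ is a large multiple of $\sqrt{1+h(P)}$.

Zhang's inequality gives no control on the degree of the solution.
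For Theorem \ref{mainbounded}, we keep $J$ fixed and prove a version of this inequality for points of bounded degree in a family (Proposition \ref{relative}).

\begin{question}
Can $C\sqrt{1+h(P)}$ be replaced by a constant in \eqref{hypothesis}, if we drop the bound on the degree of the curve?
\end{question}

\subsection{Fano varieties and polynomial identities}

Here are two consequences.
We write $H=e^h$.

\begin{corollary}
Let $X$ be a smooth Fano variety over $k$.
There is $\theta>0$ such that every $P\in X(k)$ of sufficiently large height lies on a rational curve of bounded degree, defined over an extension $k'/k$ of bounded degree, which contains at least $H(P)^\theta$ points of $X(k')$ with $H\leq 2H(P)$.
\end{corollary}

\begin{proof}
Take $D=\varnothing$.
Since $-K_X$ is ample, there is $\gamma>0$ with $\kappa\leq-\gamma h$ at points of large height.
Apply Theorem \ref{mainbounded}, and use \eqref{bend} for the rational integers $\alpha$ with $\abs\alpha\leq R$.
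The map $f$ is at most $\Delta'$-to-one, so it remains only to decrease $\theta$.
\end{proof}

\begin{corollary}
Let $F\in\ZZ[X_1,\ldots,X_N]$ have degree $\nu$ with $1\leq\nu<N$.
Suppose that the closure of $\{F=0\}$ in $\PP^N$ is smooth and transverse to the hyperplane at infinity, and fix $\eta>0$.
Then every sufficiently large solution $p\in\ZZ^N$ of $F(p)=0$ extends to a non-constant polynomial solution
\begin{equation}
F(p+x_1z+\cdots+x_dz^d)=0
\end{equation}
of bounded degree, in which the entries of $x_1,\ldots,x_d$ are algebraic integers all of whose conjugates have absolute value at most $\abs p^{\nu/N+\eta}$.
\end{corollary}

\begin{proof}
We may assume $\eta<1-\nu/N$.
Let $X$ be the closure and $D$ its part at infinity.
Then $n+1=N$ and $\kappa=(\nu-N)h+O(1)$.
Apply Theorem \ref{main} to the vector $(1,p)$ with $t=(1-\nu/N-\eta)\log\abs p$, so that $A=\eta\log\abs p+O(1)$.
The zeroth coordinate of the resulting curve is a polynomial without zeros, hence is the constant $1$.
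\end{proof}

\section{Background}

\subsection{Places and heights}

Our reference for heights is \cite{bombierigubler}.
For a place $v$ of a number field $K$, the absolute value $\abs\cdot_v$ extends a standard one on $\QQ$, and $\CC_v$ is the completed algebraic closure of $K_v$.
We put $n_v=[K_v:\QQ_v]/[K:\QQ]$.
Thus $\sum_{v\mid\infty}n_v=1$, the product formula reads $\sum_vn_v\log\abs a_v=0$, and $h([p])=\sum_vn_v\log\abs p_v\geq 0$.
Such sums are unchanged by enlarging $K$.
We may enlarge $k$, and so we assume that the components of $D$ are defined over it.

An \emph{adelic constant} is a family of numbers $0<c_v\leq 1$, indexed by the places of $k$, with $c_v=1$ for almost all $v$ and $c_v\in\abs{k^\times}_v$ for finite $v$.
At a place of an extension of $k$, we use the number attached to the place below.
For quantities depending on $v$, we write $a\lesssim b$ when $c_va\leq b$ for an adelic constant $c$ depending only on the fixed data.

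We fix an adelic metric on $K_X+D$.
Changing $\kappa$ by a bounded function is harmless, so we take
\begin{equation}\label{kappadef}
\kappa(P)=-\sum_vn_v\log\norm\omega_v
\end{equation}
for any nonzero element $\omega$ of the fiber of $K_X+D$ at $P$.

We write $\rd K$ for the root discriminant of $K$, and we use the following classical facts.
\begin{enumerate}[label=(M\arabic*)]
\item\label{mone} (Minkowski.) Let $b_v>0$ equal $1$ for almost all $v$ and lie in $\abs{K^\times}_v$ for finite $v$.
If $\sum_vn_v\log b_v\geq\frac 12\log\rd K$, then some $\beta\in K^\times$ has $\abs\beta_v\leq b_v$ for all $v$.
\item\label{mtwo} (Minkowski; see \cite{bombierivaaler}.) A hermitian $\cO_K$-lattice of rank $r$ and normalized Arakelov degree $\lambda$ has a rank one sublattice of degree at least $\lambda/r-\frac 12\log\rd K-O_r(1)$.
\item\label{mthree} (Silverman \cite{silverman}.) A point $P$ of degree at most $\Delta$ in a projective space satisfies $\log\rd k(P)=O_{k,\Delta}(1+h(P))$.
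\end{enumerate}

\subsection{Bounded sets}\label{boundedsec}

Cover $X$ by finitely many affine open sets $U$, each with a closed embedding into an affine space.
Since $X$ is projective, there is an adelic constant $b$ such that, for every $v$, every $P\in X(\CC_v)$ lies in some $U$ in which its coordinates have absolute value at most $b_v^{-1}$ \cite[Section 2.6]{bombierigubler}.
We then say that $P$ is \emph{$v$-bounded in $U$}.
An algebraic point of $U$ is $v$-bounded in $U$ for almost all $v$.

On the set of points of $U$ with coordinates $\lesssim 1$, any fixed regular function is $\lesssim 1$.
It follows that a fixed tuple of functions generating the unit ideal has norm $\gtrsim 1$ there.
Likewise, a fixed frame of an adelically metrized line bundle has norm both $\lesssim 1$ and $\gtrsim 1$.

\subsection{Zhang's inequality}

Let $Y$ be a geometrically integral projective variety over a number field $K$.
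Let $L$ be an ample line bundle on $Y$ with a semipositive adelic metric in the sense of \cite{zhang}.
We need only the following example.
At each place $v$, the metric is $\norm\Phi_v=\abs\Phi_v/\max_i(\abs{y_i}_v/\rho_i)$, where the sections $y_i\in H^0(Y,L)$ generate $L$ and $\rho_i>0$.
These data may depend on $v$, but at almost all places the $y_i$ are the same and $\rho_i=1$.

Choose a basis of $H^0(Y,L^q)$, and let $\mu_v$ be the Haar measure on $H^0(Y,L^q)\otimes K_v$ which gives volume one to the unit polydisk in this basis.
Put
\begin{equation}
\chi(L^q)=\frac 1{[K:\QQ]}\sum_v\log\mu_v\Bigl\{\Phi:\sup_{Y(\CC_v)}\norm\Phi_v\leq 1\Bigr\}.
\end{equation}
By the product formula, this does not depend on the basis.

\begin{theorem}[Zhang]\label{zhangthm}
We have
\begin{equation}
\inf_{y\in Y(\Qbar)}h_L(y)\leq\lim_{q\to\infty}\frac{\chi(L^q)}{q\dim H^0(Y,L^q)}.
\end{equation}
\end{theorem}

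Indeed, by the arithmetic Hilbert--Samuel formula \cite[Theorem 1.7]{zhang}, the limit is the normalized height $\hat c_1(L)^{\dim Y+1}/((\dim Y+1)\deg_LY)$.
By the theorem on successive minima \cite[Theorem 1.10]{zhang}, this is at least the average of the successive minima of $h_L$, each of which is at least $\inf h_L$.
See also \cite[Section 7]{ballay}.

\section{A weighted Siegel lemma}

Fix integers $s\geq 2$ and $J\geq 1$.
Let $V=(\AA^s)^J$, with points $u=(u_1,\ldots,u_J)$, and let scalars act by $a\cdot u=(au_1,a^2u_2,\ldots,a^Ju_J)$.
An automorphism $g$ of $V$ is \emph{graded} when it commutes with this action.
It then has the triangular form
\begin{equation}
g(u)_j=g_ju_j+(\text{a polynomial in }u_1,\ldots,u_{j-1}),\qquad g_j\in\mathrm{GL}_s.
\end{equation}

\begin{definition}[Weighted height]\label{weighteddef}
Suppose that for each place $v$ of $K$ we are given a graded automorphism $g^v$ of $V$ over $K$ and radii $r_{1,v},\ldots,r_{J,v}>0$.
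Suppose that $g^v$ is the identity and $r_{j,v}=1$ for almost all $v$.
For nonzero $u\in V(\Qbar)$, put
\begin{equation}
\norm u_v=\max_j\biggl(\frac{\abs{g^v(u)_j}_v}{r_{j,v}}\biggr)^{1/j},\qquad\hat h(u)=\sum_vn_v\log\norm u_v.
\end{equation}
Here $v$ runs over the places of a field of definition of $u$ containing $K$, each with the data of the place below.
We also put
\begin{equation}
\lambda_j=\sum_vn_v\bigl(s\log r_{j,v}-\log\abs{\det g^v_j}_v\bigr).
\end{equation}
\end{definition}

We have $\norm{a\cdot u}_v=\abs a_v\norm u_v$, so $\hat h$ is invariant under scaling.

Let $\mathcal A_m$ be the space of polynomials on $V$ of weight $m$.
Let $N_j(m)$ be the sum, over the monomials in $\mathcal A_m$, of the exponent of one fixed entry of $u_j$.
By symmetry, the choice of entry does not matter.
We put $m_0=J!$.

\begin{lemma}\label{determinant}
A graded automorphism $g$ acts on $\mathcal A_m$ by pullback with determinant $\prod_j(\det g_j)^{N_j(m)}$.
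As $m\to\infty$ through multiples of $m_0$, we have
\begin{equation}
\frac{N_j(m)}{m\dim\mathcal A_m}\to\frac 1{sJj}.
\end{equation}
\end{lemma}

\begin{proof}
The nonlinear terms of $g$ raise the ordinary degree of a polynomial, so they do not affect the determinant.
What remains is a character of $(\mathrm{GL}_s)^J$, which we evaluate on diagonal matrices.

Multiply each exponent of a monomial in $\mathcal A_m$ by the weight of its variable, and divide by $m$.
This identifies the monomials with the points of an increasingly fine lattice in the standard simplex with $sJ$ vertices.
Their average tends to the barycenter, whose coordinates are $1/(sJ)$.
\end{proof}

\begin{proposition}[Weighted Siegel lemma]\label{siegel}
We have
\begin{equation}
\inf_{u\ne 0}\hat h(u)\leq-\frac 1{sJ}\sum_{j=1}^J\frac{\lambda_j}j.
\end{equation}
\end{proposition}

\begin{proof}
Let $Y=\Proj\bigoplus_m\mathcal A_m$, a weighted projective space.
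The sheaf $L=\cO_Y(m_0)$ is an ample line bundle, and $H^0(Y,L^q)=\mathcal A_{qm_0}$.
Give it the metric $\norm\Phi_v(u)=\abs{\Phi(u)}_v/\norm u_v^{m_0}$.
This metric is of the kind allowed in Theorem \ref{zhangthm}: the generating sections at $v$ are the $(m_0/j)$th powers of the entries of $g^v(u)_j$.
Its height function is $m_0\hat h$.

Let $\Phi\in\mathcal A_m\otimes K_v$ have supremum norm at most one, where $m=qm_0$.
Then $\abs\Phi_v\leq 1$ on the set $\norm u_v\leq 1$, which is a polydisk with radii $r_{j,v}$ in the coordinates $g^v(u)$.
Expand $\Phi$ in these coordinates.
By the Cauchy inequalities, the coefficient of each monomial is bounded by the inverse of the corresponding monomial in the radii.
The product of these bounds is $\prod_jr_{j,v}^{-sN_j(m)}$.
We return to the monomials in $u$ by a linear map whose determinant is given by Lemma \ref{determinant}.
Summing over $v$, we obtain
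\begin{equation}
\chi(L^q)\leq-\sum_jN_j(m)\lambda_j.
\end{equation}
Now divide by $m\dim\mathcal A_m$, and apply Theorem \ref{zhangthm} and Lemma \ref{determinant}.
\end{proof}

\begin{lemma}[Rescaling]\label{rescale}
If $\hat h(u)<-\delta$, then there is $a\in\Qbar^\times$ with $\norm{a\cdot u}_v\leq 1$ at all finite places and $\norm{a\cdot u}_v\leq e^{-\delta}$ at all infinite places.
\end{lemma}

\begin{proof}
Let $K'\supseteq K$ be a field of definition of $u$.
For an integer $q$, consider the bounds $b_v=\norm u_v^{-q}$ at finite places and $b_v=(e^\delta\norm u_v)^{-q}$ at infinite places.
Then $\sum_vn_v\log b_v=q(-\hat h(u)-\delta)$ tends to infinity with $q$.
Only finitely many $b_v$ differ from $1$, so rounding down to the value groups has bounded cost.
For large $q$, \ref{mone} gives $\beta\in K'^\times$ with $\abs\beta_v\leq b_v$, and we take $a=\beta^{1/q}$.
\end{proof}

\section{Heights of jets}

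From now on $s=n+1$.
Let $\hat X\subseteq\AA^{N+1}\setminus 0$ be the cone over $X$, which is smooth of dimension $s$.
Fix a tuple $G$ of forms of a common degree $\nu\geq 1$ which cuts out $D$ as a subscheme of $X$.
If $D=\varnothing$, we take the coordinates.

\subsection{Uniform coordinates}

\begin{definition}[Chart]
A \emph{chart} is an affine open set $U\subseteq X$, on which some homogeneous coordinate $X_i$ does not vanish, together with a closed embedding $(\tau,w):U\to\AA^n\times\AA^m$ satisfying the following conditions:
\begin{itemize}
\item The image is cut out by $m$ equations $Q(\tau,w)=0$, and $\partial Q/\partial w$ is invertible on $U$.
\item The divisor $D\cap U$ is cut out by $\tau_1\cdots\tau_\ell$ for some $\ell\geq 0$.
\item The functions $X_0/X_i,\ldots,X_N/X_i$ are among the entries of $w$.
\end{itemize}
We write $\omega_U=d\log\tau_1\wedge\cdots\wedge d\log\tau_\ell\wedge d\tau_{\ell+1}\wedge\cdots\wedge d\tau_n$ for the resulting frame of $K_X+D$.
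\end{definition}

Every point of $X$ lies in a chart.
Indeed, it has an affine neighborhood with an \'etale map $\tau$ to $\AA^n$ adapted to $D$.
An \'etale algebra has a presentation as in the first condition \cite[Tag 00U9]{stacks}, and adding further functions to $w$ preserves this form.
We fix a finite cover of $X$ by charts, and we use it to define boundedness as in Section \ref{boundedsec}.

For $P=[p]\in U\setminus D$, the chart gives formal coordinates $\upsilon=(\upsilon_0,\ldots,\upsilon_n)$ on $\hat X$ centered at $p$:
\begin{equation}\label{coordinates}
\upsilon_0=\frac{X_i}{p_i}-1,\qquad\upsilon_l=\frac{\tau_l}{\tau_l(P)}-1\quad(1\leq l\leq\ell),\qquad\upsilon_l=\tau_l-\tau_l(P)\quad(l>\ell).
\end{equation}
We write $\varphi(\upsilon)=p+\sum_{\alpha\ne 0}\varphi_\alpha\upsilon^\alpha$ for the inverse parameterization of $\hat X$.
It is defined over any extension of $k$ containing the entries of $p$.

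\begin{lemma}[Uniform coordinates]\label{uniform}
There is an adelic constant $c$ such that the following hold whenever $P=[p]\notin D$ is $v$-bounded in $U$.
\begin{enumerate}[label=(\alph*)]
\item\label{uniforma} We have $\sup_{\alpha\ne 0}\abs{\varphi_\alpha}_vc_v^{\abs\alpha}\leq\abs p_v$ if $v$ is finite, and $\sum_{\alpha\ne 0}\abs{\varphi_\alpha}_vc_v^{\abs\alpha}\leq\abs p_v$ if $v$ is infinite.
\item\label{uniformb} For $\upsilon\in\CC_v^s$ with $\abs\upsilon_v<c_v$, we have $\abs{G(p)}_v\lesssim\abs{G(\varphi(\upsilon))}_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the norm of a power series on a polydisk, we mean the supremum (for finite $v$) or the sum (for infinite $v$) of the sizes of its terms.
This norm is submultiplicative.

Put $\tau=\tau(P)+\tau'$ and $w=w(P)+w'$.
After multiplying by the inverse of $\partial Q/\partial w(P)$, the equations of $U$ become
\begin{equation}
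w'=\Lambda\tau'+S(\tau',w').
\end{equation}
Here $\Lambda$ is linear, and $S$ is a polynomial of bounded degree with no terms of degree less than two.
All coefficients are values at $P$ of fixed regular functions on $U$, so they are $\lesssim 1$.
Substitute $\tau'=a^2\tau''$ and $w'=aw''$ with $\abs a_v\leq 1$.
We obtain an equation $w''=T(\tau'',w'')$ in which all coefficients of $T$ are $\lesssim\abs a_v$.
Let $\abs a_v$ be a sufficiently small adelic constant.
At a finite place, $T$ then has integral coefficients, and so does the formal solution $w''(\tau'')$ obtained by iteration.
At an infinite place, $T$ is a contraction of the set of power series without constant term which have norm at most one on the unit polydisk.
In both cases, $w'(\tau')$ has norm at most one on the polydisk of radius $\abs a_v^2$.

Each $\tau'_l$ equals $\upsilon_l$ or $\tau_l(P)\upsilon_l$, and $\abs{\tau_l(P)}_v\lesssim 1$.
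So for some adelic constant $c$, the series $w'$ has norm at most one on the polydisk of radius $c_v$ in the variables $\upsilon$.
The entries of $\varphi$ are $p_i(1+\upsilon_0)$ times entries of $w$, so $\varphi-p$ has norm $\lesssim\abs p_v$ there.
Since it has no constant term, we obtain \ref{uniforma} by decreasing $c$.

We may assume that $c_v\leq\frac 12$ at infinite places.
For $\abs\upsilon_v<c_v$, the point $[\varphi(\upsilon)]$ lies in $U$ and has coordinates $\lesssim 1$.
On $U$, the tuple $G/X_i^\nu$ is $\tau_1\cdots\tau_\ell$ times a tuple which generates the unit ideal.
Therefore, up to adelic constants on both sides, $\abs{G(\varphi(\upsilon))}_v$ equals
\begin{equation}
\abs{p_i(1+\upsilon_0)}_v^\nu\prod_{l=1}^\ell\abs{\tau_l(P)(1+\upsilon_l)}_v.
\end{equation}
Each $\abs{1+\upsilon_l}_v$ equals $1$ at a finite place and is at least $\frac 12$ at an infinite place.
Comparing with $\upsilon=0$ gives \ref{uniformb}.
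\end{proof}

\subsection{The weighted height on jets}\label{jetheight}

Fix an adelic constant $\varepsilon$.
It is needed only for Proposition \ref{otherbundles}, and may otherwise be taken to be $1$.
Constants below may depend on $\varepsilon$.

Let $P=[p]\notin D$ with $p\in K^{N+1}$, and let $J\geq 1$ and $t\geq 0$.
Choose a chart $U_*$ containing $P$.
For each place $v$ of $K$, choose a chart $U_v$ in which $P$ is $v$-bounded, with $U_v=U_*$ for almost all $v$.

A \emph{$J$-jet} at $p$ is a map $\operatorname{Spec}\Qbar[z]/(z^{J+1})\to\hat X$ sending $0$ to $p$.
In the coordinates \eqref{coordinates} of $U_*$, it is a polynomial $\upsilon=u_1z+\cdots+u_Jz^J$.
This identifies the space of jets with $V$, and the scalar action with rescaling of $z$.
Passing to the coordinates of $U_v$ is thus a graded automorphism $g^v$ of $V$ over $K$.
We choose the radii
\begin{equation}\label{radii}
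r_{j,v}=c_v\varepsilon_v\quad(v\text{ finite}),\qquad r_{j,v}=\frac{c_v\varepsilon_ve^{-t}}{j(j+1)}\quad(v\text{ infinite}),
\end{equation}
with $c$ as in Lemma \ref{uniform}.
Definition \ref{weighteddef} now gives norms $\norm\cdot_v$ and a height $\hat h$ on jets.

\begin{lemma}\label{volume}
There is a constant $C_1$, independent of $P$, $J$, and $t$, such that
\begin{equation}
\frac{\lambda_j}s\geq\frac{-\kappa(P)}s-t-\log(j(j+1))-C_1.
\end{equation}
\end{lemma}

\begin{proof}
For every $j$, the matrix $g^v_j$ is the Jacobian matrix at $p$ of the change of coordinates.
In a chart $U$, we have $d\upsilon_0\wedge\cdots\wedge d\upsilon_n=d\log X_i\wedge\omega_U$ at $p$.
Changing $i$ alters $d\log X_i$ by a form pulled back from $X$, whose product with $\omega_U$ vanishes.
Hence
\begin{equation}\label{jacobian}
\det g^v_j=(\omega_{U_v}/\omega_{U_*})(P).
\end{equation}
Since $P$ is $v$-bounded in $U_v$, we have $1\lesssim\norm{\omega_{U_v}(P)}_v\lesssim 1$.
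It follows from \eqref{kappadef} that $\sum_vn_v\log\abs{\det g^v_j}_v=\kappa(P)+O(1)$.
Now insert \eqref{radii}.
\end{proof}

\section{From jets to curves}

\subsection{Closing up}

A jet determines a unique polynomial $x(z)=p+x_1z+\cdots+x_Jz^J$ with values in $\AA^{N+1}$ which agrees with it modulo $z^{J+1}$.
We call this its \emph{Taylor polynomial}.
It is non-constant when the jet is nonzero.

\begin{proposition}[Closing up]\label{closing}
There is a constant $B\geq 1$, independent of $P$, $J$, and $t$, with the following property.
Put $\delta=B(1+h(P))/J$.
Let $u$ be a nonzero jet with $\norm u_v\leq 1$ at all finite places and $\norm u_v\leq e^{-\delta}$ at all infinite places.
Then its Taylor polynomial is a small curve of radius $e^\delta$ and size $e^{-t}$.
Moreover, the inequalities in Definition \ref{smalldef} hold with an additional factor $\varepsilon_v$ on the right.
\end{proposition}

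\begin{proof}
Fix a place $v$.
Let $\upsilon(z)=\sum_{j\leq J}g^v(u)_jz^j$ represent the jet in the chart $U_v$, and let $\varphi$ be the parameterization belonging to that chart.
Consider the power series
\begin{equation}
y(z)=\varphi(\upsilon(z))=p+\sum_{j\geq 1}y_jz^j.
\end{equation}
It depends on $v$, but $y_j=x_j$ for $j\leq J$.
If $v$ is finite, the coefficients of $\upsilon(z)$ have absolute value at most $c_v\varepsilon_v$.
If $v$ is infinite, then $\sum_j\abs{g^v(u)_j}_ve^{j\delta}\leq c_v\varepsilon_ve^{-t}$, since $\sum_j1/(j(j+1))\leq 1$.
By Lemma \ref{uniform}\ref{uniforma}, we conclude that
\begin{equation}\label{estimates}
\sup_{j\geq 1}\abs{y_j}_v\leq\varepsilon_v\abs p_v\quad(v\text{ finite}),\qquad\sum_{j\geq 1}\abs{y_j}_ve^{j\delta}\leq\varepsilon_ve^{-t}\abs p_v\quad(v\text{ infinite}).
\end{equation}
This gives the required inequalities.
It remains to show that $x(z)$ lies over $X\setminus D$.
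Put $\rho_v=1$ at finite places and $\rho_v=e^\delta$ at infinite places, so that $\sum_vn_v\log\rho_v=\delta$.

Let $F$ be one of a fixed finite set of homogeneous generators of the ideal of $X$.
The polynomial $F(x(z))$ is divisible by $z^{J+1}$.
Let $a$ be its coefficient of $z^j$, where $j>J$.
By \eqref{estimates} and submultiplicativity, we have $\abs a_v\rho_v^j\lesssim\abs p_v^{\deg F}$, with a constant independent of $j$ and $J$.
If $a\ne 0$, the product formula gives
\begin{equation}
j\delta\leq\deg F\cdot h(P)+O(1).
\end{equation}
This contradicts $J\delta=B(1+h(P))$ when $B$ is large.
So $F(x(z))$ vanishes identically.

Now suppose that $G(x(z_0))=0$ for some $z_0\in\Qbar$.
This includes the possibility that $x(z_0)=0$.
We have $z_0\ne 0$, since $G(p)\ne 0$.
We claim that at every place,
\begin{equation}\label{avoid}
\abs{G(p)}_v\lesssim(\abs{z_0}_v/\rho_v)^{J+1}\abs p_v^\nu.
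\end{equation}
If $\abs{z_0}_v\geq\rho_v$, this follows from $\abs{G(p)}_v\lesssim\abs p_v^\nu$.
Otherwise $\abs{\upsilon(z_0)}_v<c_v$.
By \eqref{estimates}, the vectors $x(z_0)$ and $y(z_0)$ have norm $\lesssim\abs p_v$, and they differ by at most $(\abs{z_0}_v/\rho_v)^{J+1}\abs p_v$.
Lemma \ref{uniform}\ref{uniformb} therefore gives
\begin{equation}
\abs{G(p)}_v\lesssim\abs{G(y(z_0))}_v=\abs{G(y(z_0))-G(x(z_0))}_v\lesssim(\abs{z_0}_v/\rho_v)^{J+1}\abs p_v^\nu,
\end{equation}
as claimed.
Take logarithms in \eqref{avoid} and sum over $v$ with the weights $n_v$.
The left side gives $h([G(p)])\geq 0$, and $z_0$ drops out by the product formula.
We obtain $(J+1)\delta\leq\nu h(P)+O(1)$, which is again a contradiction when $B$ is large.
\end{proof}

\subsection{Choosing the order}

\begin{proof}[Proof of Theorem \ref{main}]
Write $T=1+h(P)$.
Choose $C$ with
\begin{equation}
C\geq 4B,\qquad C^2\geq 32B,\qquad C\geq 4(C_1+2\log 3),
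\end{equation}
and suppose that $A\geq C\sqrt T$.
Put $J=\lceil\exp(4BT/A)\rceil$.
For $j\leq J$, we have
\begin{equation}
C_1+\log(j(j+1))\leq C_1+2\log 3+\frac{8BT}A\leq\frac A4+\frac A4.
\end{equation}
Lemma \ref{volume} thus gives $\lambda_j/s\geq A/2$, and so
\begin{equation}
\frac 1s\sum_{j=1}^J\frac{\lambda_j}j\geq\frac A2\log(J+1)>2BT.
\end{equation}
By Proposition \ref{siegel}, there is a nonzero jet with $\hat h(u)<-BT/J=-\delta$.
Rescale it by Lemma \ref{rescale}, and apply Proposition \ref{closing}.
We obtain a small curve of size $e^{-t}$ and degree at most $J$.
Its radius is $e^\delta\geq 1$, so it is also a small curve of radius $1$.
The last assertion follows from \eqref{break} on choosing $t$ so that equality holds in \eqref{hypothesis}.
\end{proof}

\subsection{Other line bundles}

\begin{proposition}\label{otherbundles}
Fix finitely many morphisms $\psi$ from $X$ to projective spaces.
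After changing the constants, the curves in Theorems \ref{main} and \ref{mainbounded} may be chosen so that $h(\psi(f(\infty)))\leq h(\psi(P))+\log 3$ for each $\psi$.
\end{proposition}

\begin{proof}
In both theorems, the curve comes from Proposition \ref{closing}.
We show that it is enough to take $\varepsilon$ small.

Enlarging $k$, we may assume that $\psi$ is defined over it.
Represent $\psi$ by finitely many tuples $\Psi$ of forms of a common degree $\nu'$, each representing $\psi$ wherever it is nonzero, with no zero on $X$ common to all of them.
By the Nullstellensatz, at each place $v$ one of these tuples has $\abs{\Psi(p)}_v\gtrsim\abs p_v^{\nu'}$.
Let $\Psi_b(p)$ be its largest entry.
By \eqref{estimates}, the polynomial $\Psi(x(z))-\Psi(p)$ has norm $\lesssim\varepsilon_v\abs p_v^{\nu'}$ on the unit disk.
Choose $\varepsilon$ so that this norm is at most $\abs{\Psi_b(p)}_v$ at finite places and at most $\frac 12\abs{\Psi_b(p)}_v$ at infinite places.
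On the open unit disk, $\Psi_b(x(z))$ then has no zeros, and $\abs{\Psi(x(z))}_v\leq a_v\abs{\Psi_b(x(z))}_v$.
Here $a_v=1$ at finite places and $a_v=3$ at infinite places.

Represent $\psi\circ f$ by a vector $q(z)$ of polynomials without common zeros.
Since $\Psi(x(z))$ is a polynomial multiple of $q(z)$, the same two statements hold for $q$ and $q_b$.
The Mahler measure of $q_b$ (its Gauss norm, if $v$ is finite) therefore equals $\abs{q_b(0)}_v$, and that of any entry of $q$ is at most $a_v\abs{q(0)}_v$.
The leading coefficient of a polynomial is bounded by its Mahler measure.
So the top coefficient of $q$, which represents $\psi(f(\infty))$, has norm at most $a_v\abs{q(0)}_v$.
Now sum over $v$.
\end{proof}

\section{Bounding the field of definition}

\subsection{Small points in families}

Let $\pi:Y\to S$ be a flat projective morphism of pure relative dimension $d$ onto a smooth projective variety, all defined over a number field.
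Let $\xi$ be a $\pi$-ample line bundle, and write $\deg\xi$ for its degree on a fiber.
Put
\begin{equation}
\Theta(Y/S)=\frac{\pi_*(\xi^{d+1}\cap[Y])}{(d+1)\deg\xi}\in\Pic(S)_\QQ.
\end{equation}
This class is compatible with base change to other smooth projective varieties.
By Riemann--Roch \cite[Chapter 18]{fulton}, we have
\begin{equation}\label{grr}
\frac{c_1(\pi_*\xi^m)}{m\operatorname{rank}\pi_*\xi^m}\to\Theta(Y/S)
\end{equation}
modulo numerical equivalence.
Fix an ample height $h_S\geq 0$ on $S$.
Recall that, given $\eta>0$, the height of a class which is numerically sufficiently close to zero is at most $\eta h_S+O(1)$ in absolute value.

\begin{proposition}\label{relative}
Fix $\eta>0$ and $\Delta$.
Over every point $P\in S(\Qbar)$ of degree at most $\Delta$, there is a point $y\in Y(\Qbar)$ of bounded degree with
\begin{equation}
h_\xi(y)\leq h_{\Theta(Y/S)}(P)+\eta h_S(P)+O(1).
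\end{equation}
\end{proposition}

\begin{proof}
As in the proof of Zhang's inequality, we cut the fiber by a small section and use induction on $d$.
Write $\Theta=\Theta(Y/S)$.

By Noetherian induction, it is enough to treat a dense open subset of each integral closed subvariety $Z\subseteq S$.
Let $S_1\to Z$ be a generically finite surjection from a smooth projective variety.
Over a dense open subset of $Z$, points of bounded degree lift to points of bounded degree with $h_{S_1}=O(1+h_S)$.
Since $\eta$ is arbitrary, we may replace $S$ by $S_1$, and we need only treat a dense open subset $S^\circ$ of it.

Choose $S_1$ so that the reduced components of the generic fiber are geometrically integral and their closures $Y_i$ are flat.
For flatness, resolve the rational maps to the Hilbert scheme.
Then $\Theta$ is a convex combination of the classes $\Theta(Y_i/S)$.
So for each $P$, one of these classes has height at most $h_\Theta(P)+O(1)$.
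We may therefore assume that $Y$ is integral and that its fibers over $S^\circ$ are geometrically integral.
If $d=0$, then $Y=S$ and $\Theta=\xi$, and we are done.

Suppose $d>0$.
For large $m$, the sheaf $E=\pi_*\xi^m$ is locally free, of rank $r$ say, and its formation commutes with base change.
Let $S'\to S$ be the bundle of lines in $E$, and let $\zeta$ be the dual of the tautological line bundle.
Fix an integral model and a hermitian metric for $E$.
Applying \ref{mtwo} to its fiber at $P\in S^\circ$ gives a point $P'\in S'$, with the same field of definition, such that
\begin{equation}
h_\zeta(P')\leq-\frac{h_{\det E}(P)}r+\frac 12\log\rd k(P)+O_m(1).
\end{equation}
By \ref{mthree}, the middle term is $O(1+h_S(P))$, with a constant independent of $m$.
In view of \eqref{grr}, we can fix $m$ so large that
\begin{equation}\label{smallsection}
\frac{h_\zeta(P')}m\leq-h_\Theta(P)+\frac\eta 2h_S(P)+O(1).
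\end{equation}
Since $\zeta$ is ample relative to $S$, it follows that $h_{S'}(P')=O(1+h_S(P))$.

The universal section of $\xi^m\otimes\zeta$ cuts out a divisor in $Y\times_SS'$.
This divisor is flat over the inverse image $S'^\circ$ of $S^\circ$.
Choose a smooth projective birational model $S''\to S'$, isomorphic over $S'^\circ$, over which it extends to a flat family $Y''\subseteq Y\times_SS''$.
The divisor of the universal section on $Y\times_SS''$ is the sum of $Y''$ and an effective cycle lying over $S''\setminus S'^\circ$.
Intersect with $\xi^d$, push forward, and divide by $m\deg\xi$.
Since $\xi$ is relatively ample, we obtain
\begin{equation}
d\cdot\Theta(Y''/S'')+W=(d+1)\Theta+\frac\zeta m,
\end{equation}
where $W$ is an effective $\QQ$-divisor disjoint from $S'^\circ$.
The height $h_W$ is bounded below on $S'^\circ$, so \eqref{smallsection} gives
\begin{equation}
h_{\Theta(Y''/S'')}(P')\leq h_\Theta(P)+\frac\eta 2h_S(P)+O(1).
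\end{equation}
We still have $h_{S''}(P')=O(1+h_S(P))$, because $S'^\circ\to S''$ is a morphism.
The fiber of $Y''$ over $P'$ lies in the fiber of $Y$ over $P$.
So we conclude by applying the induction hypothesis to $Y''\to S''$ at $P'$, with a sufficiently small number in place of $\eta$.
\end{proof}

\subsection{The bundle of jets}

\begin{proof}[Proof of Theorem \ref{mainbounded}]
Put $t=0$, and fix $J$ so that $\gamma H_J\geq s(B+3)$, where $H_J=1+\frac 12+\cdots+\frac 1J$.
Constants may now depend on $J$.

We first assemble the spaces of jets into a family over $X$.
Consider the change between the coordinates \eqref{coordinates} of two charts $U$ and $U'$.
Its coefficients do not depend on the choice of $p$ over $P$, and they are regular functions of $P$ on all of $U\cap U'$, including along $D$.
Indeed, the Taylor coefficients in $\upsilon$ of a regular function are regular.
Moreover, each boundary coordinate of $U'$ is locally a unit times a monomial in those of $U$, and $X_{i'}/X_i$ is a unit.
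The products $U\times\Proj\bigoplus_m\mathcal A_m$ therefore glue to a bundle of weighted projective spaces $\pi:Y\to X$, with the relatively ample line bundle $\xi=\cO(m_0)$.

By Lemma \ref{determinant} and \eqref{jacobian}, the determinant of $\pi_*\cO(m)$ is $\sum_jN_j(m)$ times $K_X+D$.
So \eqref{grr} gives a numerical equivalence
\begin{equation}\label{thetajets}
\frac{\Theta(Y/X)}{m_0}\equiv\frac{H_J}{sJ}(K_X+D).
\end{equation}
The norm $\norm u_v^{m_0}$ is defined, up to adelic constants, by generating sections of $\xi$ over a chart in which $P$ is $v$-bounded.
Hence $\hat h=h_\xi/m_0+O(1)$, uniformly in $P$.

Now let $P$ be as in the theorem, with $p$ defined over $k(P)$, and put $\delta=B(1+h(P))/J$.
By Proposition \ref{relative} and \eqref{thetajets}, there is a point $y$ of bounded degree over $P$ with
\begin{equation}\label{margin}
\hat h(y)\leq\frac{H_J}{sJ}\kappa(P)+\frac{h(P)}J+O(1)\leq-\frac{(B+2)h(P)}J+O(1)\leq-\delta-\frac{h(P)}J,
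\end{equation}
provided $h_0$ is large.
In particular, $y$ has height $O(1+h(P))$ with respect to an ample class on $Y$.
Represent $y$ by a jet $u$ having one entry equal to $1$.
The entries of $u$ are roots, of bounded order, of values at $y$ of finitely many fixed rational functions.
They thus have bounded degree and height $O(1+h(P))$.
By \ref{mthree}, the field $K'=k(P,u)$ has bounded degree and satisfies $\log\rd K'=O(1+h(P))$.

We now repeat the proof of Lemma \ref{rescale} with $q$ a multiple of $m_0$.
At finite places, $\norm u_v^q$ lies in the value group of $K'$, so no rounding is needed.
By \eqref{margin}, the hypothesis of \ref{mone} holds once $qh(P)/J\geq\frac 12\log\rd K'$.
We may therefore take $q$ independent of $P$, and the rescaled jet is defined over a field of bounded degree.
So is its Taylor polynomial.
By Proposition \ref{closing}, this is a small curve of degree at most $J$, size $1$, and radius $e^\delta\geq e^{\theta h(P)}$, where $\theta=B/J$.
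\end{proof}

\begin{thebibliography}{99}

\bibitem{ballay}
F.~Balla\"y, \emph{Successive minima and asymptotic slopes in Arakelov geometry}, Compos. Math. \textbf{157} (2021), arXiv:2002.06026.

\bibitem{bogomolovmcquillan}
F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, Foliation theory in algebraic geometry, Springer, 2016.

\bibitem{bombierigubler}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{bombierivaaler}
E.~Bombieri and J.~Vaaler, \emph{On Siegel's lemma}, Invent. Math. \textbf{73} (1983).

\bibitem{bost}
J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001).

\bibitem{chentseng}
J.-C.~Chen and H.-H.~Tseng, \emph{On rational curves relative to a divisor}, arXiv:2611.05809.

\bibitem{davidphilippon}
S.~David and P.~Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa \textbf{28} (1999).

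\bibitem{demailly}
J.-P.~Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011).

\bibitem{jets}
B.~Dong, G.~Gao, B.~Guo, Z.~Sun, B.~Wu, and S.-Y.~Xie, \emph{Constructing rational curves via jets on projective varieties with non-nef canonical bundle}, arXiv:2609.28465.

\bibitem{duguoxie}
Y.-H.~Du, B.~Guo, and S.-Y.~Xie, \emph{Analytic construction of rational curves on Fano manifolds}, arXiv:2609.11612.

\bibitem{fulton}
W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{greengriffiths}
M.~Green and P.~Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980.

\bibitem{jlr}
E.~Jovinelly, B.~Lehmann, and E.~Riedl, \emph{Optimal bounds in bend-and-break}, preprint, 2025.

\bibitem{keelmckernan}
S.~Keel and J.~McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. \textbf{140} (1999).

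\bibitem{miyaokamori}
Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986).

\bibitem{mori}
S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979).

\bibitem{roythunder}
D.~Roy and J.~L.~Thunder, \emph{An absolute Siegel's lemma}, J. Reine Angew. Math. \textbf{476} (1996).

\bibitem{silverman}
J.~H.~Silverman, \emph{Lower bounds for height functions}, Duke Math. J. \textbf{51} (1984).

\bibitem{stacks}
The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem{zhang}
S.-W.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995).

\end{thebibliography}

\end{document}
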